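\documentclass[10pt,a4paper]{amsart}
\usepackage[left=3.3cm,right=3.3cm,top=4cm,bottom=3.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,enumitem,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}^+}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypotheses}
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity in nonlinear elasticity]{Partial regularity for energy minimisers in three-dimensional nonlinear elasticity}
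\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimisers of strongly quasiconvex elastic energies in three dimensions, with $W(F)\to\infty$ as $\det F\to0^+$, are $C^{1,\alpha}$ and have positive Jacobian on an open set of full measure. The energy is required to be $p$-coercive for some $p>3$ and to satisfy a multiplicative doubling condition. For minimisers among limits of injective maps the blow-up may be arbitrarily slow, and no control of the inverse deformation is needed. For minimisers among all orientation-preserving maps we cover logarithmic blow-up and two ranges of power laws. The proof rests on a gluing theorem that respects the determinant constraint, which also gives existence of minimisers for quasiconvex energies of this type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the regularity of minimisers of the elastic energy
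\begin{equation}\label{eq:energy}
\cW(u)=\int_\Omega W(\nabla u)\dd x,
\end{equation}
where $\Omega\subset\R^3$ is bounded and open and $u\colon\Omega\to\R^3$ is a deformation. Since matter can be neither inverted nor compressed to zero volume, the stored energy is required to satisfy
\begin{equation}\label{eq:barrier}
W(F)=\infty\ \text{ if }\det F\le0,\qquad W(F)\to\infty\ \text{ as }\det F\to0^+.
\end{equation}
Minimisers were shown to exist by \textsc{Ball} \cite{Ball77} when $W$ is polyconvex and coercive.

For finite integrands of polynomial growth, the theorem of \textsc{Evans} \cite{Evans} (see also \textsc{Acerbi \& Fusco} \cite{AF}) states that minimisers of strongly quasiconvex integrals are $C^{1,\alpha}$ away from a closed null set. \textsc{De Filippis, Kristensen, Mingione, \& Strong} \cite{DKMS} recently showed that this set has less than full dimension. An example of \textsc{Guerra \& Tione} \cite{GT} shows that it can be non-empty for a strongly polyconvex integrand on a planar domain. Polyconvex integrands modelled on elasticity, but without \eqref{eq:barrier}, were treated by \textsc{Fusco \& Hutchinson} \cite{FH}.

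These results do not apply under \eqref{eq:barrier}, a gap which is discussed in the list of open problems of \textsc{Ball} \cite{Ball02}. Their proofs compare $u$ with $\eta a+(1-\eta)u$, where $a$ is affine and $\eta$ is a cutoff, and this map will in general have infinite energy. Nor can one rely on the Euler-Lagrange system, whose Lipschitz solutions may be nowhere $C^1$ by the work of \textsc{M\"uller \& \v Sver\'ak} \cite{MS}. Regularity is known under a-priori hypotheses on the solution. We mention \textsc{Bauman, Owen, \& Phillips} \cite{BOP} and \textsc{Foss} \cite{Foss} for planar elasticity, and \textsc{Irving} \cite{Irving} for extremals of finite Legendre-Hadamard integrands whose gradient is small in BMO.

Here we prove partial regularity under \eqref{eq:barrier} in three dimensions, with no a-priori regularity assumption on the minimiser. To our knowledge no such theorem has appeared in the literature, even for the model energy $|F|^4-\log\det F$.

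\subsection{Setup and main results}

We write $\GL$ for the set of $3\times3$ matrices with positive determinant. Further conventions are collected in Section \ref{sec:notation}.

\begin{hyp}\label{hyp:W}
Let $W\colon\R^{3\times3}\to[1,\infty]$ satisfy the following for some $p>3$ and $K\ge2$.
\begin{enumerate}[label=(H\arabic*),start=0]
\item $W$ is continuous, and is finite precisely on $\GL$.
\item $|F|^p\le KW(F)$ for all $F$.
\item $W(P_1FP_2)\le KW(F)$ for all $F$, whenever $|P_1-I|,|P_2-I|\le1/K$.
\end{enumerate}
\end{hyp}

The first two conditions imply \eqref{eq:barrier}. The third is an integrated form of the stress bounds $|W'(F)F^t|+|F^tW'(F)|\le CW(F)$ from \cite{Ball02}. We say that $u$ has \emph{finite energy} if $u\in W^{1,p}(\Omega,\R^3)$ and $\cW(u)<\infty$.

\begin{hyp}\label{hyp:A}
The class $\cA(\Omega)$ of admissible deformations is given by one of the following three settings.
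\begin{enumerate}[label=(\Alph*)]
\item $\cA(\Omega)$ consists of the finite-energy maps that are locally uniform limits of continuous injective maps $\Omega\to\R^3$. Nothing further is assumed about $W$.
\item $\cA(\Omega)$ consists of all finite-energy maps, and $|\cof F|^2\le KW(F)\det F$ on $\GL$.
\item $\cA(\Omega)$ consists of all finite-energy maps, and there is $\sigma\in(0,\frac12)$ such that $W(FP)\le K(\det P)^{-\sigma}W(F)$ for all $F,P\in\GL$ with $|P|\le1$.
\end{enumerate}
\end{hyp}

Setting (A) expresses non-interpenetration of matter, and is a local form of the approximate invertibility considered by \textsc{Kr\"omer} \cite{Kromer}. Its elements need not be injective. Settings (B) and (C) use the class of \cite{Ball77}. We call $u\in\cA(\Omega)$ a \emph{minimiser} if $\cW(u)\le\cW(v)$ for all $v\in\cA(\Omega)$ such that $u-v$ has compact support in $\Omega$.

\begin{hyp}\label{hyp:Q}
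$W$ is $C^2$ on $\GL$, and for each compact $\cK\subset\GL$ there is $\lambda>0$ such that
\begin{equation}\label{eq:sqc}
\int_{Q_1}W(A+\nabla\varphi)-W(A)\dd x\ge\lambda\int_{Q_1}\min\{1,|\nabla\varphi|^2\}\dd x
\end{equation}
for all $A\in\cK$ and $\varphi\in W^{1,p}_0(Q_1,\R^3)$.
\end{hyp}

We measure the distance of a gradient from $A\in\GL$ by
\[
e_A(F)=\min\{1,|F-A|^2\}\,W(F).
\]

\begin{thm}[$\eps$-regularity theorem]\label{thm:eps}
Assume Hypotheses \ref{hyp:W}--\ref{hyp:Q}. For each compact $\cK\subset\GL$ and $\alpha\in(0,1)$ there is $\eps>0$ with the following property. If $u$ is a minimiser, $Q_R(x_0)\subset\Omega$, and
\[
\fint_{Q_R(x_0)}e_A(\nabla u)\dd x\le\eps
\]
for some $A\in\cK$, then $u$ is $C^{1,\alpha}$ on $\overline{Q_{R/2}(x_0)}$ and $\det\nabla u>0$ there.
\end{thm}

The smallness condition holds near almost every point, which gives our main result.

\begin{thm}[Partial regularity]\label{thm:main}
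Assume Hypotheses \ref{hyp:W}--\ref{hyp:Q}, and let $u$ be a minimiser. Then there is an open set $\Omega_0\subset\Omega$ with $|\Omega\setminus\Omega_0|=0$ such that $u\in C^{1,\alpha}_{\rm loc}(\Omega_0,\R^3)$ for all $\alpha<1$. In $\Omega_0$ we have $\det\nabla u>0$, and $\dv W'(\nabla u)=0$ weakly. If $W$ is smooth on $\GL$, then $u$ is smooth in $\Omega_0$.
\end{thm}

The standard examples are the Ogden energies. Writing $s_k(F)$ for the singular values of $F$, these take the form
\begin{equation}\label{eq:ogden}
W(F)=\sum_ia_i\sum_{k=1}^3s_k(F)^{p_i}+\sum_jb_j\sum_{k=1}^3s_k(\cof F)^{q_j}+h(\det F)
\end{equation}
on $\GL$. The sums are finite, the second may be empty, and $a_i,b_j>0$, $p_i,q_j\ge1$.

\begin{cor}[Ogden materials]\label{cor:ogden}
Let $W$ be given by \eqref{eq:ogden} with $p=\max_ip_i>3$. Let $h\colon(0,\infty)\to[1,\infty)$ be convex and $C^2$, with $h(0^+)=\infty$ and $h(2d)+h(d/2)\le Ch(d)$. Then the conclusion of Theorem \ref{thm:main} holds for every minimiser in setting (A). It holds for every minimiser among all finite-energy maps if, on $(0,1]$, either
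\begin{enumerate}[label=(\roman*)]
\item $h(d)\ge cd^{-s}$ with $s>0$ and $\frac2q+\frac1s\le1$, where $q$ is the largest of $p/2$ and the $q_j$; or
\item $h(d)$ is comparable to $1+|\log d|$, or to $d^{-s}$ with $0<s<\frac12$.
\end{enumerate}
\end{cor}

Most of our work goes into the following replacement for the usual cutoff. It involves no convexity assumption.

\begin{thm}[Gluing theorem]\label{thm:glue}
Assume Hypotheses \ref{hyp:W} and \ref{hyp:A}, and let $\cK\subset\GL$ be compact. There are $c,C>0$ depending only on $W$ and $\cK$ such that the following holds. Let $1\le t<s\le2$, $\overline{Q_s}\subset\Omega$ and $u\in\cA(\Omega)$. Let $a$ be affine with $\nabla a=A\in\cK$, and suppose
\[
\int_{Q_s}W(\nabla u)\dd x\le M,\qquad\sup_{Q_s}|u-a|\le\delta,\qquad0<\delta\le c(s-t).
\]
Then there are $v^+\in\cA(\Omega)$ and a finite-energy map $v^-$ with
\[
(v^+,v^-)=(a,u)\ \text{ in }Q_t,\qquad(v^+,v^-)=(u,a)\ \text{ in }\Omega\setminus Q_s,
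\]
such that, with $C_1=C_1(W,\cK,M,s-t)$,
\begin{equation}\label{eq:glue}
\int_{Q_s\setminus Q_t}e_A(\nabla v^\pm)\dd x\le C\int_{Q_s\setminus Q_t}e_A(\nabla u)+\frac{|u-a|^2}{(s-t)^2}\dd x+C_1\delta^{2p}.
\end{equation}
\end{thm}

The first problem in \cite{Ball02} asks for an existence theorem for quasiconvex energies satisfying \eqref{eq:barrier}. Theorem \ref{thm:glue} answers this for our class of energies. Here we use the $W^{1,p}$-quasiconvexity of \textsc{Ball \& Murat} \cite{BM}, which is \eqref{eq:sqc} with $\lambda=0$.

\begin{thm}[Existence for quasiconvex energies]\label{thm:lsc}
Assume Hypotheses \ref{hyp:W} and \ref{hyp:A}, and let $W$ be $W^{1,p}$-quasiconvex. If $u_j\in\cA(\Omega)$ have bounded energy and $u_j\rightharpoonup u$ in $W^{1,p}$, then $u\in\cA(\Omega)$ and $\cW(u)\le\liminf_j\cW(u_j)$. In particular, if $\Omega$ is a Lipschitz domain and $g\in\cA(\Omega)$, then $\cW$ attains its minimum among the maps in $\cA(\Omega)$ that equal $g$ on a given subset of $\partial\Omega$ of positive area.
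\end{thm}

Several cases are not covered. We need $p>3$, which excludes the neo-Hookean and Mooney-Rivlin energies of quadratic growth. Outside setting (A), the exponents $s$ between the two ranges of Corollary \ref{cor:ogden} are left open. We also do not address boundary regularity or the dimension of $\Omega\setminus\Omega_0$.

\subsection{Connection to cutoff methods and geometric topology}

Cutoff constructions for planar bi-Lipschitz and quasiconformal maps are due to \textsc{Bene\v sov\'a \& Kru\v z\'ik} \cite{BKr} and \textsc{Bene\v sov\'a \& Kampschulte} \cite{BKa}. For $p$ below the dimension, \textsc{Koumatos, Rindler, \& Wiedemann} \cite{KRW} restore the sign of the Jacobian by convex integration. \textsc{Conti \& Dolzmann} \cite{CD} obtain relaxation under \eqref{eq:barrier} when the quasiconvex envelope is polyconvex.

We never add two maps. The maps $v^\pm$ are assembled from copies of $u$ composed with locally bi-Lipschitz maps, so that the energy is controlled by (H2). The outline is that of the torus trick of \textsc{Kirby} \cite{Kirby} and \textsc{Edwards \& Kirby} \cite{EK}, and of its Lipschitz version by \textsc{Sullivan} \cite{Sullivan}: lift $u$ through an immersion, and fill in the holes that remain. We immerse the skeleton of a Whitney decomposition, so that the lifted map tends to the identity where the cubes accumulate.

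The main difficulty is to fill a hole with finite energy. The classical formulas involve $u^{-1}$, which here may not exist. We instead collapse a ball in the target and its preimage in the source at matching rates, so that the two scalings cancel in the gradient. That the preimage can be collapsed is a quantitative form of the cellularity arguments of \textsc{Brown} \cite{Brown} and \textsc{McMillan} \cite{McMillan}, which we obtain from least area spheres. The $k$th step of the collapse loses a factor $\exp(Ck^C)$. This loss is affordable because the collapse can be made doubly exponential in $k$.

\subsection{Basic notation}\label{sec:notation}

We write $Q_r(x)=x+(-r,r)^3$ and $B_r(x)$ for open cubes and balls, omitting the centre if $x=0$. Matrices carry the Euclidean norm, and $\langle P\rangle=|P|+|P^{-1}|$ for $P\in\GL$. We put $e=e_I$ and
\[
D(u;U)=\int_Ue(\nabla u)+|u(x)-x|^2\dd x.
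\]
The constants $c,C>0$ may vary between occurrences.

Maps in $W^{1,p}$ are identified with their continuous representatives. As $p>3$, they are locally H\"older continuous with exponent $\beta=1-3/p$, are differentiable almost everywhere, and satisfy the area formula. They also satisfy
\begin{equation}\label{eq:degree}
\int_O\phi(u)\det\nabla u\dd x=\int_{\R^3}\phi(y)\deg(u,O,y)\dd y
\end{equation}
for relatively compact open sets $O$ and $\phi\in C_c(\R^3\setminus u(\partial O))$; see \cite{FG}.

\section{Interior regularity for minimisers}\label{sec:regularity}

We first show how Theorems \ref{thm:eps} and \ref{thm:main} follow from the gluing theorem, which is proved in Sections \ref{sec:prelim} and \ref{sec:glue}. In this section constants may depend on $W$ and on a compact set $\cK\subset\GL$.

\subsection{Estimates for \texorpdfstring{$W$}{W}}

By polar decomposition, each $P\in\GL$ is a product of at most $C\log\langle P\rangle$ matrices within $1/K$ of $I$. Hence (H2) gives $\kappa=\kappa(K)$ such that
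\begin{equation}\label{eq:poly}
W(P_1FP_2)\le(\langle P_1\rangle\langle P_2\rangle)^\kappa W(F).
\end{equation}
Let $A,A'\in\cK$. Treating $F$ near $A$ and away from $A$ separately, we have
\begin{gather}
|F-A|^2+|F-A|^p\le Ce_A(F),\qquad e_A(F)\le W(F)\le C(1+e_A(F)),\label{eq:e1}\\
e_{A'}(F)\le C(e_A(F)+|A-A'|^2),\qquad C^{-1}e_A(F)\le e(A^{-1}F)\le Ce_A(F).\label{eq:e2}
\end{gather}
Since $P_1FP_2^{-1}-I=P_1(F-I)P_2^{-1}+(P_1-P_2)P_2^{-1}$, estimates \eqref{eq:poly} and \eqref{eq:e1} also give
\begin{equation}\label{eq:conj}
e(P_1FP_2^{-1})\le C\Lambda^{2\kappa+4}\left(e(F)+|P_1-P_2|^2\right)\qquad\text{if }\langle P_1\rangle,\langle P_2\rangle\le\Lambda.
\end{equation}

For the rest of this section assume Hypotheses \ref{hyp:Q}, and consider the shifted integrand
\[
W_A(F)=W(F)-W(A)-W'(A):(F-A).
\]
Taylor's theorem near $A$, and (H1) away from $A$, show that
\[
|W_A(F)|\le Ce_A(F),\qquad e_A(F)\le2W_A(F)+C\min\{1,|F-A|^2\}.
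\]
So \eqref{eq:sqc} improves to
\begin{equation}\label{eq:coercive}
\int_Qe_A(A+\nabla\varphi)\dd x\le C\int_QW_A(A+\nabla\varphi)\dd x
\end{equation}
for all cubes $Q$ and $\varphi\in W^{1,p}_0(Q,\R^3)$.

Taking the second variation in \eqref{eq:sqc}, we see that $W''$ satisfies a strict Legendre-Hadamard condition, uniformly on $\cK$. For unit vectors $\xi,\zeta$ the function $t\mapsto W(F(I+t\xi\otimes\zeta))$ is therefore convex on $[-1/K,1/K]$, where it takes values in $[0,KW(F)]$. It follows that
\[
T(F)=F^tW'(F)-W(F)I\qquad\text{satisfies}\qquad|T(F)|\le CW(F).
\]
If $u$ is a minimiser and $\varphi\in C_c^\infty(\Omega,\R^3)$, then $u\circ(\id+t\varphi)^{-1}$ is admissible for small $t$. Its energy is $\int W(\nabla u(I+t\nabla\varphi)^{-1})\det(I+t\nabla\varphi)\dd x$. The bound on $T$ and (H2) allow us to differentiate under the integral as in \cite{Ball02}, giving
\begin{equation}\label{eq:inner}
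\int_\Omega T(\nabla u):\nabla\varphi\dd x=0.
\end{equation}

\subsection{Caccioppoli-type inequality}

As in \cite{Irving}, it suffices to have a Caccioppoli inequality that retains a small multiple of the excess on the right-hand side. The derivation follows \textsc{Evans} \cite{Evans}.

\begin{lem}[Caccioppoli-type inequality]\label{lem:cacc}
There is $C=C(W,\cK)$ such that for each $\eta>0$ there is $\eps>0$ with the following property. Let $u$ be a minimiser, $\overline{Q_{2R}}\subset\Omega$, and let $a$ be affine with $\nabla a=A\in\cK$. If
\[
Y:=\fint_{Q_{2R}}e_A(\nabla u)+R^{-2}|u-a|^2\dd x\le\eps,
\]
then
\[
\fint_{Q_R}e_A(\nabla u)\dd x\le\frac C{R^2}\fint_{Q_{2R}}|u-a|^2\dd x+\eta Y.
\]
\end{lem}

\begin{proof}
We may assume $R=1$ and $0<Y\le1$. By \eqref{eq:e1} and Morrey's inequality, $\int_{Q_2}W(\nabla u)\dd x\le C$ and $\sup_{Q_2}|u-a|\le\delta:=CY^{1/p}$. Fix $1\le t<s\le2$. If $\eps$ is small in terms of $s-t$, Theorem \ref{thm:glue} provides $v^\pm$. Put $g(t)=\int_{Q_t}e_A(\nabla u)\dd x$. By \eqref{eq:coercive} applied to $v^--a$, and by minimality, we have
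\begin{align*}
c\,g(t)&\le\int_{Q_t}W_A(\nabla u)\dd x+\int_{Q_s\setminus Q_t}W_A(\nabla v^-)\dd x,\\
\int_{Q_s}W_A(\nabla u)\dd x&\le\int_{Q_s\setminus Q_t}W_A(\nabla v^+)\dd x.
\end{align*}
We combine these using $|W_A|\le Ce_A$ and \eqref{eq:glue}, and fill the hole. This gives
\[
g(t)\le\vartheta g(s)+\frac1{(s-t)^2}\int_{Q_2}|u-a|^2\dd x+C_{s-t}Y^2
\]
with $\vartheta=\vartheta(W,\cK)<1$. Choose $\mu\in(\sqrt\vartheta,1)$ and iterate $k$ times along the radii $2-\mu^i$. If $\eps$ is small in terms of $k$, we obtain
\[
g(1)\le\vartheta^kg(2)+C\int_{Q_2}|u-a|^2\dd x+C_kY^2,
\]
with $C$ independent of $k$. Now choose $k$ large and then $\eps$ small.
\end{proof}

\subsection{Harmonic approximation and interior regularity}

Define the excess
\[
E(x,r;A)=\fint_{Q_r(x)}e_A(\nabla u)\dd y.
\]

\begin{lem}[Excess decay]\label{lem:decay}
There is $C_*=C_*(W,\cK)$ such that for each $\tau\in(0,\frac14)$ there is $\eps>0$ with the following property. If $u$ is a minimiser, $Q_r(x)\subset\Omega$, $A\in\cK$ and $E(x,r;A)\le\eps$, then some $A'\in\GL$ satisfies
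\[
|A'-A|^2\le C_*E(x,r;A),\qquad E(x,\tau r;A')\le C_*\tau^2E(x,r;A).
\]
\end{lem}

\begin{proof}
Suppose this fails for some $\tau$. After rescaling there are minimisers $u_j$ on domains containing $Q_1$, and matrices $A_j\to A$ in $\cK$, which violate the conclusion and satisfy $0<\eps_j^2:=\fint_{Q_1}e_{A_j}(\nabla u_j)\dd x\to0$. Write $u_j=c_j+A_jx+\eps_jw_j$, where $w_j$ has mean zero on $Q_1$. By \eqref{eq:e1} we may assume $w_j\to w$ weakly in $W^{1,2}(Q_1)$ and strongly in $L^2(Q_1)$, with $\|w\|_{W^{1,2}}\le C$.

Since $T$ is $C^1$ and $|T|\le CW$, for each $\eta>0$ we have
\[
|T(F)-T(A_j)-T'(A_j)(F-A_j)|\le\eta|F-A_j|+C_\eta e_{A_j}(F).
\]
Dividing \eqref{eq:inner} by $\eps_j$ and passing to the limit gives $\int T'(A)\nabla w:\nabla\varphi\dd x=0$ for $\varphi\in C_c^\infty(Q_1,\R^3)$. Now
\[
T'(A)\nabla w=A^tW''(A)\nabla w+\left[(\nabla w)^tW'(A)-(W'(A):\nabla w)I\right],
\]
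and the bracket is divergence-free. Hence $\dv W''(A)\nabla w=0$. By linear theory \cite[Chapter 10]{Giusti} we have $|\nabla w|+|\nabla^2w|\le C$ on $Q_{1/2}$.

Put $A_j'=A_j+\eps_j\nabla w(0)$ and $a_j(x)=c_j+\eps_jw(0)+A_j'x$. Then $|A_j'-A_j|\le C\eps_j$. For large $j$, the $L^2$ convergence and \eqref{eq:e2} give
\[
\tau^{-2}\fint_{Q_{2\tau}}|u_j-a_j|^2\dd x\le C\tau^2\eps_j^2,\qquad\fint_{Q_{2\tau}}e_{A_j'}(\nabla u_j)\dd x\le C\tau^{-3}\eps_j^2.
\]
Apply Lemma \ref{lem:cacc} with $\eta=\tau^5$, on a fixed compact neighbourhood of $\cK$ in $\GL$. For large $j$ it gives $\fint_{Q_\tau}e_{A_j'}(\nabla u_j)\dd x\le C\tau^2\eps_j^2$. The constants do not depend on $\tau$, so this is a contradiction if $C_*$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $\cK'\subset\GL$ be a compact neighbourhood of $\cK$. Take $C_*$ from Lemma \ref{lem:decay} for $\cK'$, and fix $\tau$ with $C_*\tau^2\le\tau^{2\alpha}$. For $x\in Q_{R/2}(x_0)$ we have $E(x,R/2;A)\le8\eps$. If $\eps$ is small, induction gives $A_0=A,A_1,\dots$ with
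\[
E(x,\tau^kR/2;A_k)\le8\eps\tau^{2\alpha k},\qquad|A_{k+1}-A_k|^2\le8C_*\eps\tau^{2\alpha k},
\]
the second estimate keeping every $A_k$ in $\cK'$. By \eqref{eq:e1} and Campanato's criterion, $\nabla u$ is $C^{0,\alpha}$ on $\overline{Q_{R/2}(x_0)}$. Moreover $\nabla u(x)=\lim_kA_k\in\cK'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega_0$ be the open set of points near which $u$ is $C^1$ with positive Jacobian. Almost every $x_0$ is a Lebesgue point of both $\nabla u$ and $W(\nabla u)$, with values $A\in\GL$ and $W(A)$. As
\[
e_A(F)\le|W(F)-W(A)|+W(A)|F-A|,
\]
we have $E(x_0,R;A)\to0$ as $R\to0$, so $x_0\in\Omega_0$ by Theorem \ref{thm:eps}. That theorem also applies at each point of $\Omega_0$, for every $\alpha<1$.

If $\varphi$ is smooth and supported in a small ball in $\Omega_0$, then for small $t$ we can write $u+t\varphi=u\circ\psi_t$, with $\psi_t$ a $C^1$ diffeomorphism equal to the identity outside that ball. So $u+t\varphi$ is admissible, and the Euler-Lagrange system holds in $\Omega_0$. Higher regularity follows from Schauder theory.
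\end{proof}

\section{Preliminaries for the gluing construction}\label{sec:prelim}

This section contains three geometric lemmas which do not involve $W$. In each of them what matters is the size of the constants.

\subsection{Spheres of controlled geometry}

We use two results on minimal surfaces. The first is the sphere theorem of \textsc{Meeks \& Yau} \cite[Theorem 7]{MY}. If $N$ is a compact Riemannian three-manifold with strictly convex boundary, then $\pi_2(N)$ is generated as a $\pi_1(N)$-module by conformal maps $f_1,\dots,f_k\colon S^2\to N$ with the following properties. Each $f_i$ has least area among the maps outside the submodule generated by $f_1,\dots,f_{i-1}$, and each is an embedding or doubly covers an embedded projective plane.

The second is the estimate of \textsc{Schoen} \cite{Schoen}. The second fundamental form of a closed, two-sided, stable minimal surface in a three-manifold is bounded in terms of local bounds on the ambient geometry.

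\begin{lem}[Collared spheres]\label{lem:sphere}
Let $f\colon S^2\to\R^3\setminus B_{20}$ be Lipschitz, with non-zero winding number about $0$ and area at most $a$, counted with multiplicity. Then there is an $e^{Ca}$-bi-Lipschitz embedding of $S^2\times[0,1]$ into the $10$-neighbourhood of $f(S^2)$ whose image separates $0$ from $\infty$. Here $C$ is an absolute constant.
\end{lem}

\begin{proof}
All constants in this proof are absolute. Note that $a\ge1$.

\textbf{Step 1: An embedded sphere}. Take the union of the unit lattice cubes within distance $3$ of $f(S^2)$. Let $\chi$ be the convolution of its indicator function with a fixed mollifier supported in $B_1$. Up to translation, only finitely many functions can occur as the restriction of $\chi$ to a neighbourhood of a lattice cube. By Sard's theorem there are therefore absolute constants $t_0\in(0,1)$ and $c>0$ such that $|\nabla\chi|\ge c$ on $\{\chi=t_0\}$.

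Let $N$ be the component of $\{\chi\ge t_0\}$ containing $f(S^2)$. It lies in the $6$-neighbourhood of $f(S^2)$. In the metric $g=e^{-2\Lambda\chi}|\mathrm dx|^2$, a Euclidean principal curvature $k$ of $\partial N$ becomes $e^{\Lambda\chi}(k+\Lambda|\nabla\chi|)$. So $\partial N$ is strictly convex for a large absolute $\Lambda$. The metric $g$ is comparable to the Euclidean one, and each of its derivatives obeys an absolute bound.

The winding number about $0$ is a $\pi_1(N)$-invariant homomorphism $\pi_2(N)\to\mathbb Z$. Let $f_i$ be the first Meeks-Yau generator on which it does not vanish. Then $f$ lies outside the submodule generated by the earlier ones, so $f_i$ has Euclidean area at most $Ca$. Since $\R^3$ contains no projective plane, $f_i$ parametrises an embedded sphere $\Sigma$, which encloses $B_{10}$. By the maximum principle $\Sigma$ avoids $\partial N$, so it is a stable minimal surface for $g$.

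By Schoen's estimate and elliptic regularity there is $r_0>0$ such that the intrinsic $r_0$-ball about each $x\in\Sigma$ is a graph over $T_x\Sigma$, with small gradient and bounded higher derivatives. Each such ball has area at least $c$, so the intrinsic diameter of $\Sigma$ is at most $Ca$.

\textbf{Step 2: Separation of sheets}. Suppose $x,x'\in\Sigma$ have intrinsic distance at least $r_0$, and $|x-x'|\le c_0$ with $c_0$ small. The intrinsic $r_0/3$-balls about them are disjoint and have bounded curvature, so their tangent planes are nearly parallel. They therefore contain two disjoint graphs of small gradient over a disc of fixed radius about $x$ in $T_x\Sigma$. Both solve the minimal surface equation of $g$. Their difference has a sign and solves a linear uniformly elliptic equation with bounded coefficients, so it satisfies Harnack's inequality.

Let $\nu$ be either Euclidean unit normal field of $\Sigma$, and put
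\[
d(x)=\min\bigl\{c_0,\ \inf\{t>0:x+t\nu(x)\in\Sigma\}\bigr\}.
\]
If $d(x)<c_0$, we apply the above with $x'=x+d(x)\nu(x)$. This gives $d(y)\le Cd(x)$ for all $y$ in an intrinsic ball of fixed radius about $x$. The same inequality is trivial if $d(x)=c_0$. Now $d=c_0$ at a point of $\Sigma$ farthest from the origin if $\nu$ is the outer normal, and at a nearest point if $\nu$ is the inner normal. Chaining from that point gives $d\ge d_0:=e^{-Ca}$ on $\Sigma$, for both normals.

For $x,x'$ as at the start of this step, the sheet through $x'$ meets the normal line at $x$ within distance $2|x-x'|$ of $x$. Hence any two points at intrinsic distance at least $r_0$ satisfy $|x-x'|\ge d_0/2$. It follows that $(x,t)\mapsto x+c\,d_0t\,\nu(x)$ is an $e^{Ca}$-bi-Lipschitz embedding of $\Sigma\times[0,1]$, where $\Sigma$ carries its intrinsic metric.

\textbf{Step 3: Parametrisation}. Let $\phi\colon\Sigma\to S^2$ be a conformal diffeomorphism taking three points at mutual distance at least $1$ to the cube roots of unity. By Step 1, each point of $\Sigma$ is the centre of a $C$-bi-Lipschitz isothermal chart, defined on the unit disc, whose image has diameter less than $1$. In this chart $\phi$ omits two of the three values. After a rotation of $S^2$ it is thus a univalent holomorphic function $\psi$ omitting $\infty$ and a point of the closed unit disc.

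On the disc of radius $\frac12$, Koebe's distortion and one-quarter theorems show that $|\psi'|$ is comparable to $|\psi'(0)|$ and that $|\psi'|\le8(1+|\psi|)$. So $|\psi'|/(1+|\psi|^2)$ varies there by a bounded factor. By chaining, the conformal factor of $\phi$ varies by a factor of at most $e^{Ca}$ over $\Sigma$. Its square has integral $4\pi$, so $\phi$ is $e^{Ca}$-bi-Lipschitz. We conclude by composing with the embedding from Step 2.
\end{proof}

\subsection{Shrinking the inside of a collar}

The next lemma is the argument of \textsc{Brown} \cite{Brown} with the constants recorded. See \textsc{Gauld \& V\"ais\"al\"a} \cite{GV} for the Lipschitz Schoenflies theorem.

\begin{lem}\label{lem:shrink}
Let $\iota\colon S^2\times[0,1]\to B_5\setminus B_2$ be an $L$-bi-Lipschitz embedding whose image separates $0$ from $\infty$. Let $X$ be the closed region bounded by its inner boundary sphere, and $U$ the open region bounded by its outer one. Then there is a $CL^C$-bi-Lipschitz homeomorphism $H$ of $\R^3$, equal to the identity outside $U$, with $H(X)\subset B_1$. Here $C$ is absolute.
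\end{lem}

\begin{proof}
We work in $S^3=\R^3\cup\{\infty\}$ with the chordal metric. Call a Lipschitz constant \emph{controlled} if it is at most $CL^C$, and a distance controlled if it is at least $C^{-1}L^{-C}$. We use the following fact three times.

\textbf{Claim}: Let $b$ be a ball of controlled radius, and $Z$ a compact set missing the concentric ball $10b$. Let $b'$ be a ball of controlled radius centred at a point $z\in Z$. Then there is a controlled bi-Lipschitz homeomorphism of $S^3$ which maps $Z$ into $b'$, and is the identity on $b$ and on a controlled ball about $z$.

Indeed, rotate the centre of $b$ to $\infty$. Then $Z\subset B_R$ and $b\cap B_{4R}=\emptyset$ for some $1\le R\le CL^C$. Take a radial map about $z$ with piecewise linear profile, which is the identity near $z$ and outside $B_{3R}(z)$, and sends $B_{2R}(z)$ into $b'$.

Assume $\partial X=\iota(S^2\times\{0\})$ and put $Y=S^3\setminus U$. Define $q\colon S^3\to S^3$ by
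\[
q(X)=\{0\},\qquad q(Y)=\{\infty\},\qquad q(\iota(\omega,t))=\tan(\pi t/2)\,\omega.
\]
This map has controlled Lipschitz constant. So does $q^{-1}$, locally, at points at a controlled distance from $\{0,\infty\}$. Choose an open ball $b$ of controlled radius with $10b\subset\iota(S^2\times[\frac14,\frac34])$, and put $\Delta=S^3\setminus b$.

The set $q(\Delta)$ misses a ball of controlled radius. The claim therefore gives $g_1$, equal to the identity near $\infty$, with $g_1(q(\Delta))\subset\{|y|>1\}$. Define $\tilde q=q^{-1}\circ g_1\circ q$ on $\Delta\setminus Y$ and $\tilde q=\id$ on $Y$. Then $\tilde q$ is the identity in a controlled neighbourhood of $Y$. It collapses $X$ to the point $z=q^{-1}(g_1(0))$, identifies no other points, and omits $X\supset B_2$ from its image. Its local Lipschitz constant is controlled, as is that of $\tilde q^{-1}$ at a controlled distance from $z$. Since $q(U\cap\Delta)$ contains a fixed ball about $0$, the set $\tilde q(U\cap\Delta)$ contains a controlled ball $b'$ about $z$.

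The claim now gives $g_2$, equal to the identity near $z$, with $g_2(\tilde q(\Delta))\subset b'$. Define $h=\tilde q^{-1}\circ g_2\circ\tilde q$ on $\Delta\setminus X$ and $h=\id$ on $X$. Wherever $h(x)\ne x$, both $\tilde q(x)$ and $g_2(\tilde q(x))$ lie at a controlled distance from $z$. So $h\colon\Delta\to U$ is an embedding with controlled local bi-Lipschitz constant.

Finally the claim gives $g_3$, equal to the identity on $b$, with $g_3(X)\subset B_1\subset X$. Let $H=h\circ g_3\circ h^{-1}$ on $h(\Delta)$ and $H=\id$ elsewhere. This is a homeomorphism, and $H(X)=g_3(X)\subset B_1$. The chordal and Euclidean metrics are comparable on $U\subset B_5$, so the local bounds for $H$ and $H^{-1}$ give the global ones by integration along segments.
\end{proof}

\subsection{Immersions of a Whitney skeleton}\label{sec:whitney}

Let $S=\partial Q_n$ for a positive integer $n$. Let $\mathscr Q$ be the family of maximal closed dyadic cubes of side at most $1$ that do not meet $S$. Write $x_Q$ and $\ell(Q)$ for the centre and side of $Q$. These cubes tile $\R^3\setminus S$, and the sides of two that touch differ by a factor of at most $2$. We call $Q$ \emph{outer} if it and all the cubes touching it have side $1$, and \emph{inner} otherwise. The inner cubes lie within distance $2$ of $S$ in the maximum norm.

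We use the following case of the Smale-Hirsch theorem \cite{Hirsch}; see also \cite[Section 7.2]{EM}. Let $\varsigma\subset\R^3$ be a closed segment or square, and let $\pi$ be a smooth immersion into $\R^3$ of a three-dimensional neighbourhood of $\partial\varsigma$. Suppose $\nabla\pi|_{\partial\varsigma}$ extends to a continuous map $P\colon\varsigma\to\GL$. Then some immersion of a neighbourhood of $\varsigma$ agrees with $\pi$ near $\partial\varsigma$, and its derivative on $\varsigma$ is homotopic to $P$ relative to $\partial\varsigma$.

\begin{lem}\label{lem:immersion}
There are absolute constants $c_1,R_1>0$, and for each $Q\in\mathscr Q$ an orientation-preserving smooth immersion
\[
\pi_Q\colon\{x:\dist(x,\partial Q)\le2c_1\ell(Q)\}\to B_{R_1}(x_Q),
\]
such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item Up to additive constants, the maps $y\mapsto\pi_Q(x_Q+\ell(Q)y)$ belong to a finite list independent of $n$.
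\item $\pi_Q=\pi_{Q'}$ within distance $c_1\ell(Q)$ of $Q\cap Q'$, for $Q\neq Q'$.
\item $\pi_Q=\id$ if $Q$ is outer.
\end{enumerate}
\end{lem}

\begin{proof}
Subdivide the edges and faces of each cube by those of its smaller neighbours. This makes $\bigcup_Q\partial Q$ a cell complex of points, segments and squares. Label each vertex $v$ with the largest side $\ell(v)$ of a cube containing it, and with its coordinatewise integer part $z(v)\in\mathbb Z^3$. Call two labelled subcomplexes \emph{equivalent} if one is obtained from the other by applying a map $x\mapsto2^kx+b$, multiplying the labels $\ell$ by $2^k$, and adding a common vector to the labels $z$. Only finitely many classes occur among the closed cells, the complexes $\partial Q$, and the complexes $\partial Q\cup\partial Q'$ for touching cubes.

We construct a germ of an immersion along the complex. Near a vertex $v$ put
\[
\pi(x)=z(v)+\frac{x-v}{\ell(v)}.
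\]
By the theorem quoted above, this extends along each edge so that the derivative is homotopic, relative to the endpoints, to a path of positive multiples of $I$. The derivative around the boundary of each square is then null-homotopic in $\GL$, so the germ extends along the square. At both stages we choose the extension once for each equivalence class, and transport it by the equivalence. On cells whose vertices all satisfy $\ell(v)=1$ and $z(v)=v$ we choose the identity.

The germ along $\partial Q$ now depends only on the class of $\partial Q$, and we pick one representative for each class. For touching cubes the representatives agree near $Q\cap Q'$. As there are finitely many classes, (i)--(iii) hold with uniform $c_1$. The bound on the image follows from (i), since $|z(v)-x_Q|\le C$ for $v\in\partial Q$.
\end{proof}

\section{Gluing for orientation-preserving deformations}\label{sec:glue}

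We now assume Hypotheses \ref{hyp:W} and \ref{hyp:A}. In the first two subsections we work on the shell $\cS=\{1<|x|<9\}$, with a map $u\in W^{1,p}(\cS,\R^3)$ such that
\begin{equation}\label{eq:shell}
\int_{\cS}W(\nabla u)\dd x\le M,\qquad\sup_{\cS}|u-\id|\le\delta,\qquad0<\delta\le\tfrac1{10}.
\end{equation}
In setting (A) we also assume that $u$ is the uniform limit of continuous injective maps $u_j$ with $|u_j-\id|\le\frac15$. Constants that may depend on $M$ as well as $W$ are written $c_M,C_M$. For $3\le r\le4$ define the open sets
\[
V_r=B_2\cup\{x\in\cS:|u(x)|<r\}\subset B_{r+\delta}.
\]

\subsection{Compression of sublevel sets}

Fix $3\le r<r+\eta\le4$. By Morrey's inequality we can choose $\ell=c_M\eta^{1/\beta}\le\frac1{100}$ such that
\begin{equation}\label{eq:ell}
|u(x)-u(x')|\le\eta/20\qquad\text{whenever }|x-x'|\le10\ell.
\end{equation}

\begin{lem}[Approximate lifting of a sphere]\label{lem:lift}
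In settings (A) and (B) there are $\rho\in(r+\frac\eta3,r+\frac{2\eta}3)$ and a Lipschitz map $f\colon\partial B_\rho\to\cS$, of area at most $C_M/\eta$, such that $|u(f(y))-y|\le\eta/10$ for all $y\in\partial B_\rho$.
\end{lem}

\begin{proof}
\textbf{Setting (B)}. We construct an inverse following \textsc{Ball} \cite{Ball81}. The degree of $u$ is one at each point of $O=\{2<|y|<5\}$. By \eqref{eq:degree} and the area formula, almost every $y\in O$ has exactly one preimage $w(y)$. For $\phi\in C_c^\infty(O,\R^3)$ the Piola identity gives
\[
\int_Ow\dv\phi\dd y=\int x\,(\dv\phi)(u)\det\nabla u\dd x=-\int(\cof\nabla u)^t\phi(u)\dd x.
\]
Changing variables back, $w$ has weak gradient $(\nabla u)^{-1}\circ w$, and
\[
\int_O|\nabla w|^2\dd y\le\int_{\cS}\frac{|\cof\nabla u|^2}{\det\nabla u}\dd x\le KM.
\]
Choose $\rho$ such that $w|_{\partial B_\rho}$ lies in $W^{1,2}$ with Dirichlet integral at most $C_M/\eta$, and $u(w(y))=y$ for almost every $y\in\partial B_\rho$. Let $f$ be a mollification of $w$ on this sphere at a small scale $s$. Its area is at most $C_M/\eta$. By the Poincar\'e inequality in two dimensions, the mean of $|w-f(y)|$ over the disc of radius $s$ about $y$ tends to zero with $s$, uniformly in $y$. As $u$ is uniformly continuous, $u\circ f\to\id$ uniformly.

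\textbf{Setting (A)}. Let $\Gamma$ be the part of the one-skeleton of a cubical grid of side $\ell$ that lies in $\{2\le|x|\le5\}$. By Fubini's theorem we can translate the grid so that $u$ is absolutely continuous on its edges, $u$ is differentiable with invertible derivative at $\mathcal H^1$-almost every point of $\Gamma$, and $\int_\Gamma|\nabla u|\dd\mathcal H^1\le C_M\ell^{-2}$. The one-dimensional area formula for $|u|$ then gives $\rho$ in the required interval such that
\[
\Gamma\cap\{|u|=\rho\}=\{x_1,\dots,x_m\},\qquad m\le C_M\ell^{-2}\eta^{-1}.
\]
Discarding a null set of $\rho$, we may also assume the following for each $i$: the point $x_i$ is not a vertex, $u$ has an invertible affine tangent map $a_i$ at $x_i$, and the derivative of $|u|$ along the edge is non-zero there.

Put $y_i=u(x_i)$. The surface $a_i^{-1}(\partial B_\rho)$ is transverse to the edge at $x_i$, so there is $c'>0$ with
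\begin{equation}\label{eq:transverse}
\dist(a_i^{-1}(y),\Gamma)\ge c'|y-y_i|\qquad\text{for }y\in\partial B_\rho\text{ near }y_i.
\end{equation}
Take $s$ small and then $j$ large, so that $|u_j-a_i|=o(s)$ on $a_i^{-1}(\overline{B_{2s}(y_i)})$. By degree theory the image of this set under $u_j$ contains $\overline{B_s(y_i)}$. Since $u_j$ is injective, the $y_i$ are distinct and $|u_j^{-1}-a_i^{-1}|=o(s)$ on $\overline{B_s(y_i)}$. Degree theory also shows that $u_j^{-1}$ is defined on all of $\partial B_\rho$.

Define $g$ on $\partial B_\rho$ to be $a_i^{-1}$ in $B_{s/2}(y_i)$, to be $u_j^{-1}$ outside the balls $B_s(y_i)$, and by linear interpolation in between. By \eqref{eq:transverse} the interpolation avoids $\Gamma$. The compact set $\partial B_\rho\setminus\bigcup_iB_s(y_i)$ misses $u(\Gamma)$, so it misses $u_j(\Gamma)$ for large $j$. After a small perturbation away from the $y_i$, the map $g$ is therefore smooth, meets $\Gamma$ only at the $y_i$, does so transversally, and satisfies $|u\circ g-\id|\le\eta/20$.

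We now reduce the area by a projection of Federer-Fleming type. Use coordinates in which the grid has vertices $\ell\mathbb Z^3$. For small $\tau>0$, let $\vartheta\colon\R\to\R$ map $[-\tau,\tau]$ linearly onto $[-\frac\ell2,\frac\ell2]$, equal $\frac\ell2$ on $[\tau,\ell-\tau]$, and satisfy $\vartheta(t+\ell)=\vartheta(t)+\ell$. Let $f$ be obtained by applying $\vartheta$ to each component of $g$. Then $|f-g|\le\ell$, so $|u\circ f-\id|\le\eta/10$ by \eqref{eq:ell}.

The differential of $f$ has rank at most one, except where $g$ lies within distance $\tau$ of $\Gamma$ in the maximum norm. For small $\tau$ this exceptional set consists of small neighbourhoods of the $y_i$. By transversality, $f$ maps each of them injectively into a square of side $\ell$. Hence $f$ has area at most $m\ell^2\le C_M/\eta$.
\end{proof}

\begin{prop}[Compression]\label{prop:compress}
There is $L$ with $2\le L\le\exp(C_M\eta^{-1-2/\beta})$ such that the following holds. For each $t\in(0,1)$ there is a bi-Lipschitz homeomorphism $G$ of $\R^3$, equal to the identity outside $V_{r+\eta}$, with $|\nabla G|\le L$ and $|(\nabla G)^{-1}|\le L/t$ almost everywhere. Moreover, almost everywhere in $V_r$,
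\[
|\nabla G|\le tL\ \text{ in settings (A) and (B)},\qquad\det\nabla G\le tL\ \text{ in setting (C)}.
\]
\end{prop}

\begin{proof}
\textbf{Settings (A) and (B)}. The map $f$ of Lemma \ref{lem:lift} satisfies $|f(y)-y|\le\frac15$, so it has winding number one about $0$. Apply Lemma \ref{lem:sphere} to $f/\ell$ and scale back. We obtain a collar in $B_5\setminus B_2$ with bi-Lipschitz constant at most $\exp(C_M\eta^{-1}\ell^{-2})$. By \eqref{eq:ell} we have $r+\frac\eta6<|u|<r+\frac{5\eta}6$ on this collar. With $X,U$ as in Lemma \ref{lem:shrink}, we claim that
\begin{equation}\label{eq:nested}
V_r\subset X\subset U\subset V_{r+\eta}.
\end{equation}
Indeed $u|_{\partial X}$ has winding number one about each point of $B_r$, and zero about each $y$ with $|y|>r+\frac{5\eta}6$. So $\deg(u,B_8\setminus X,\cdot)$ vanishes on $B_r$, and $\deg(u,\operatorname{int}X\setminus\overline{B_2},\cdot)$ vanishes on $\{|y|>r+\frac{5\eta}6\}$. Since $\det\nabla u>0$ almost everywhere, \eqref{eq:degree} shows that $u$ omits these open sets on the respective domains. This proves \eqref{eq:nested}.

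Let $H$ be given by Lemma \ref{lem:shrink}. Let $J$ be the radial map equal to $tx$ on $B_1$ and to $x$ outside $B_2$, with linear profile in between. Then $G=J\circ H$ has the required properties, since $G=tH$ on $V_r$.

\textbf{Setting (C)}. Consider the closed cubes of a grid of side $\ell$ that meet $V_r$. Divide them into maximal rows of consecutive cubes in the direction $e_1$, and append to each row the next cube, which misses $V_r$. We obtain boxes of diameter at most $12$ with disjoint interiors. They cover $V_r$, and they lie in $V_{r+\eta}$ by \eqref{eq:ell}.

In each box let $z$ be the centre of the appended cube, and let $s(x)\in[0,1]$ be the Minkowski functional of the box with respect to $z$. Then $s\ge s_0:=\ell/24$ on $V_r$. Let $\phi$ be piecewise linear with $\phi(0)=0$, $\phi(s_0)=1-t/2$ and $\phi(1)=1$. Put
\[
G(x)=z+\frac{\phi(s(x))}{s(x)}(x-z)
\]
in each box, and $G=\id$ elsewhere. Then $|\nabla G|\le C\ell^{-2}$, and $\det\nabla G=\phi'(s)(\phi(s)/s)^2$ in the boxes. This Jacobian is at least $t/8$, and it is at most $Ct\ell^{-2}$ where $s>s_0$. So we can take $L=C\ell^{-4}$.
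\end{proof}

\subsection{Filling a hole}

\begin{prop}[Filling]\label{prop:fill}
Let $u$ be as in \eqref{eq:shell}. There is $v\in W^{1,p}(B_9,\R^3)$ with values in $B_{10}$ such that $v=u$ for $|x|\ge8$ and
\[
D(v;B_9)\le CD(u;\cS)+C_M\delta^{2p},
\]
where $C$ depends only on $W$. In setting (A), $v$ is the uniform limit of continuous injective maps $v_j\colon B_9\to B_{10}$ with $v_j=u_j$ for $|x|\ge8$.
\end{prop}

\begin{proof}
\textbf{Step 1: A filling of bounded energy}. For a small $\gamma>0$ to be chosen and $k\ge1$, put
\[
r_k=3+\frac1k,\qquad\theta_k=\exp\left(1-(1+\gamma)^{k-1}\right),\qquad t_k=\frac{\theta_{k+1}}{\theta_k}=e^{-\gamma}\theta_k^\gamma.
\]
Note that $\theta_k=t_1\cdots t_{k-1}$. Write $V^k=V_{r_k}$. Let $G_k,L_k$ be given by Proposition \ref{prop:compress} with $r=r_{k+1}$, $r+\eta=r_k$ and $t=t_k$. Since $\log L_k$ grows at most polynomially in $k$, we have
\begin{equation}\label{eq:Lambda}
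\Lambda_k:=\frac{(L_1\cdots L_k)^3}{t_k}\le C_{M,\gamma}\,\theta_k^{-2\gamma}.
\end{equation}

In the source we use $\Phi_k=G_1\circ\dots\circ G_k$. If $x\in V^k$ and $i<k$, then $G_{i+1}\circ\dots\circ G_k(x)\in V^{i+1}$, where $G_i$ compresses. So almost everywhere in $V^k$ the matrix $P_2=\theta_k(\nabla\Phi_k)^{-1}\in\GL$ satisfies $|P_2|\le\Lambda_k$, and
\begin{equation}\label{eq:Phi}
\begin{aligned}
\det\nabla\Phi_k&\le\theta_k^3\Lambda_k,&|P_2^{-1}|&\le\Lambda_k&&\text{in settings (A) and (B)},\\
\det\nabla\Phi_k&\le\theta_k\Lambda_k,&\det P_2&\ge\theta_k^2/\Lambda_k&&\text{in setting (C)}.
\end{aligned}
\end{equation}
The open sets $Z_k=\Phi_k(V^k)$ satisfy $Z_{k+1}=\Phi_k(V^{k+1})\Subset Z_k$. Their intersection $Z$ is compact. For $\gamma<\frac12$ it is null, by \eqref{eq:Lambda} and \eqref{eq:Phi}.

In the target we use $\Psi(y)=\psi(|y|)y$. Here $\psi=0$ on $[0,3]$, $\psi=1$ on $[4,\infty)$, $\psi(r_k)=\theta_k$, and $\psi$ is affine between consecutive $r_k$. For $r_{k+1}<|y|<r_k$, the matrix $P_1=\theta_k^{-1}\nabla\Psi(y)$ satisfies $\langle P_1\rangle\le Ck^2/t_k\le C\Lambda_k$.

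Define
\[
w=\Psi\circ u\circ\Phi_k^{-1}\ \text{ on }B_9\setminus Z_{k+1},\qquad w=0\ \text{ on }Z.
\]
These definitions are consistent because $\Phi_{k+1}=\Phi_k$ outside $V^{k+1}$. We have $w=u$ outside $V^1\subset B_5$, and $w(B_5)\subset B_6$. Also $|w|\le4\theta_k$ on $Z_k$, so $w$ is continuous.

By the area formula, preimages of null sets under $u$ are null. So for almost every $x\in V^k\setminus V^{k+1}$ the chain rule gives $\nabla w(\Phi_k(x))=P_1\nabla u(x)P_2$, the factors $\theta_k$ having cancelled. We now use \eqref{eq:poly} and \eqref{eq:Phi}, and in setting (C) also the hypothesis on $W$ with $P=P_2/\Lambda_k$. This gives
\[
W(\nabla w(\Phi_k(x)))\det\nabla\Phi_k(x)\le C\Lambda_k^{\kappa_1}\theta_k^\mu\,W(\nabla u(x)).
\]
Here $\kappa_1\ge1$ depends only on $W$, while $\mu=3$ in settings (A) and (B), and $\mu=1-2\sigma>0$ in setting (C). Fix $\gamma<\frac12$ with $2\gamma\kappa_1\le\mu$. We integrate over $V^k\setminus V^{k+1}$ and sum in $k$ using \eqref{eq:Lambda}, to get
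\begin{equation}\label{eq:bounded}
\int_{B_9\setminus Z}W(\nabla w)\dd x\le C_M.
\end{equation}
The map $w$ is continuous, vanishes on $Z$, and is locally $W^{1,p}$ off $Z$ with $\nabla w\in L^p$. Truncating its components near zero shows that $w\in W^{1,p}(B_9,\R^3)$.

\textbf{Step 2: Making the filling small}. Fix a smooth non-decreasing function $\zeta$ with $\zeta=0$ on $[0,6]$ and $\zeta=1$ on $[7,\infty)$. Fix an integer $m$ with $3m\ge\max\{2p,2\kappa+9\}$. Put
\[
b(x)=\delta+(1-\delta)\zeta(|x|),\qquad\Xi(x)=b(x)^mx,\qquad v=\Xi\circ w\circ\Xi^{-1}.
\]
Then $\Xi$ is a diffeomorphism of $\R^3$, and $v=u$ for $|x|\ge8$. On $\Xi(B_5)$ we have $v(x)=\delta^mw(\delta^{-m}x)$, so $D(v;\Xi(B_5))\le C_M\delta^{3m}$ by \eqref{eq:bounded}.

Now let $5\le|x|<9$, so that $w(x)=u(x)$. Since $|u(x)-x|\le\delta\le\min b$, the function $b$ is comparable to $b(x)$ on the segment $[x,u(x)]$. The singular values of $\nabla\Xi$ lie in $[b^m,Cb^{m-1}]$, and $|\nabla^2\Xi|\le Cb^{m-2}$. Hence $P_1=b(x)^{-m}\nabla\Xi(u(x))$ and $P_2=b(x)^{-m}\nabla\Xi(x)$ satisfy
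\[
\langle P_1\rangle+\langle P_2\rangle\le Cb(x)^{-1},\qquad|P_1-P_2|\le Cb(x)^{-2}|u(x)-x|.
\]
As $\nabla v(\Xi(x))=P_1\nabla u(x)P_2^{-1}$, estimate \eqref{eq:conj} gives
\[
e(\nabla v(\Xi(x)))\det\nabla\Xi(x)\le Cb(x)^{3m-2\kappa-9}\left(e(\nabla u(x))+|u(x)-x|^2\right).
\]
Also $|v(\Xi(x))-\Xi(x)|\le C|u(x)-x|$. Since $b\le1$, integration proves the stated estimate.

\textbf{Step 3: Injective approximations}. Suppose we are in setting (A). The sphere $u_j(\partial B_2)$ is bicollared, so by the generalised Schoenflies theorem \cite{Brown} it bounds a closed topological ball, which lies in $B_3$. Thus $u_j|_{\{|x|\ge2\}}$ extends to a continuous injective map $\bar u_j$ on $B_9$ with $\bar u_j(B_2)\subset B_3$. Put $\Psi_k(y)=\max\{\psi(|y|),\theta_{k+1}\}y$. The maps $w_{j,k}=\Psi_k\circ\bar u_j\circ\Phi_k^{-1}$ are continuous and injective, and equal $u_j$ for $|x|\ge5$. Considering $Z_{k+1}$ and its complement separately, we see that
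\[
\limsup_{j\to\infty}\ \sup_{B_9}|w_{j,k}-w|\le8\theta_{k+1}.
\]
We take $v_j=\Xi\circ w_{j,k(j)}\circ\Xi^{-1}$, where $k(j)\to\infty$ sufficiently slowly.
\end{proof}

\subsection{Proof of the gluing theorem}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
\textbf{Step 0: Reduction}. By \eqref{eq:e2} we can replace $u$ by $a^{-1}\circ u$ and assume $a=\id$. Choose a length $d$ comparable to $s-t$ such that $n=(s+t)/2d$ is an integer and $(s-t)/2d\ge R_1+3$. Rescale source and target by $1/d$, keeping the names $u,s,t,\delta,M$. Then $t+R_1+3\le n\le s-R_1-3$, and we may assume $\delta$ is smaller than any given absolute constant. We use the notation of Section \ref{sec:whitney}.

We will construct $v\in W^{1,p}(\Omega,\R^3)$, equal to $u$ on the outer cubes and to the identity on $S=\partial Q_n$, such that
\begin{equation}\label{eq:cut}
\int_{Q_s\setminus Q_t}e(\nabla v)\dd x\le CD(u;Q_s\setminus Q_t)+C_1\delta^{2p}.
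\end{equation}
We then put $(v^+,v^-)=(\id,v)$ in $Q_n$ and $(v^+,v^-)=(v,\id)$ outside $Q_n$. Scaling back gives \eqref{eq:glue}.

\textbf{Step 1: Lifting}. Fix an inner cube $Q$. We use the coordinate $y=(x-x_Q)/\ell(Q)$, in which $Q$ becomes a unit cube $Q^0$, and write $\pi$ for $\pi_Q$ in this coordinate. By Lemma \ref{lem:immersion}(i), $\pi$ has bounded first and second derivatives and is uniformly bi-Lipschitz on balls of a fixed radius. So for small $\delta$ and each $y$ in $N=\{\dist(\cdot,\partial Q^0)<c_1\}$ there is a unique point $\hat u(y)$ near $y$ with
\[
\pi(\hat u(y))=u(\pi(y)),
\]
and it satisfies $|\hat u(y)-y|\le C|u(\pi(y))-\pi(y)|\le C\delta$. Locally $\hat u=\pi^{-1}\circ u\circ\pi$, so $\nabla\hat u=\nabla\pi(\hat u)^{-1}\nabla u(\pi)\nabla\pi$. Since $\pi$ has bounded multiplicity, \eqref{eq:conj} gives
\begin{equation}\label{eq:lifted}
D(\hat u;N)\le CD(u;B_{R_1}(x_Q)).
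\end{equation}
In the original coordinates, the lifts for touching cubes agree near $Q\cap Q'$ by Lemma \ref{lem:immersion}(ii). By (iii) they agree with $u$ near the outer cubes.

\textbf{Step 2: Filling}. Fix an orientation-preserving diffeomorphism $\Theta$ of $\R^3$ with $\Theta(\overline{B_9})\subset\operatorname{int}Q^0$ and $Q^0\setminus\Theta(B_1)\subset N$. By \eqref{eq:conj}, conjugation by $\Theta$ or $\Theta^{-1}$ changes $D$ by at most a constant factor, for maps between fixed bounded sets. In particular $\Theta^{-1}\circ\hat u\circ\Theta$ satisfies \eqref{eq:shell}, with $C\delta$ and $C(M+1)$ in place of $\delta$ and $M$.

In setting (A), let $u_j\to u$ be continuous and injective on $\Omega$. We may assume $|u_j-\id|\le2\delta$ on $\overline{Q_s}$, so the $u_j$ have lifts $\hat u_j\to\hat u$. If $\hat u_j(y)=\hat u_j(y')$, then $|y-y'|\le C\delta$ and $\pi(y)=\pi(y')$, so $y=y'$. Thus the lifts are injective.

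In every setting we can therefore apply Proposition \ref{prop:fill} to $\Theta^{-1}\circ\hat u\circ\Theta$. We conjugate the result back by $\Theta$, use $\hat u$ on $Q^0\setminus\Theta(B_9)$, and return to the original coordinates. This defines $v$ on $Q$, and by \eqref{eq:lifted}
\[
\sup_Q|v-\id|\le C\ell(Q),\qquad\int_Qe(\nabla v)\dd x\le C|Q|\left(D(u;B_{R_1}(x_Q))+C_M\delta^{2p}\right).
\]
For inner cubes the balls $B_{R_1}(x_Q)$ lie in $Q_s\setminus Q_t$, and $\sum_Q|Q|\,1_{B_{R_1}(x_Q)}\le|B_{R_1+2}|$. Summing over $Q$ gives \eqref{eq:cut}. The map $v$ is locally $W^{1,p}$ off $S$ with $\nabla v\in L^p$. It extends continuously by the identity on $S$, because $\ell(Q)\to0$ there. Hence $v\in W^{1,p}(\Omega,\R^3)$.

\textbf{Step 3: Admissibility}. The maps $v^\pm$ have finite energy, which completes the proof in settings (B) and (C). In setting (A) we assemble maps $v_j$ in the same way, from $u_j$, its lifts, and the injective fillings of Proposition \ref{prop:fill}. They satisfy $|v_j-\id|\le C\ell(Q)$ on each inner cube, and converge to $v$ uniformly on each. So they are continuous, and $v_j\to v$ locally uniformly in $\Omega$.

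Each $v_j$ is a local homeomorphism on the connected open sets $Q_n$ and $Q_s\setminus\overline{Q_n}$. It equals $\id$ on $S$ and $u_j$ on $\partial Q_s$. Its degrees on these two sets are therefore the indicator functions of $Q_n$ and $u_j(Q_s)\setminus\overline{Q_n}$ respectively. A local homeomorphism of a connected set is open, and its degree counts preimages up to a common sign. So $v_j$ maps each of the two sets bijectively onto the corresponding one. The map equal to $\id$ in $Q_n$ and to $v_j$ elsewhere is thus continuous and injective on $\Omega$. These maps converge to $v^+$, so $v^+\in\cA(\Omega)$.
\end{proof}

\section{Further consequences}

It remains to prove the existence theorem and to check our hypotheses for the Ogden energies.

\subsection{Quasiconvex energies}

We use the blow-up method of \textsc{Fonseca \& M\"uller} \cite{FM}. Here it matters that the constant $C$ in \eqref{eq:glue} is independent of $s-t$.

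\begin{proof}[Proof of Theorem \ref{thm:lsc}]
Pass to a subsequence along which $\cW(u_j)$ tends to the lower limit and $W(\nabla u_j)\dd x$ converges weakly$^*$ to a measure $\mu$ on $\Omega$. Note that $u_j\to u$ locally uniformly. At almost every $x_0$, the map $u$ is differentiable and $m(x_0)=\lim_{r\to0}\mu(Q_r(x_0))/|Q_r|$ exists and is finite. Since $\int_\Omega m\dd x\le\lim_j\cW(u_j)$, it suffices to show that $W(A)\le m(x_0)$, where $A=\nabla u(x_0)$.

Fix $t\in(1,2)$. We can choose $r_k\to0$ and $j_k\to\infty$ such that the maps
\[
w_k(x)=r_k^{-1}\left(u_{j_k}(x_0+r_kx)-u(x_0)\right)
\]
converge to $Ax$ uniformly on $Q_2$, with
\[
\limsup_k\int_{Q_2}W(\nabla w_k)\dd x\le m(x_0)|Q_2|,\qquad\liminf_k\int_{Q_t}W(\nabla w_k)\dd x\ge m(x_0)|Q_t|.
\]
By weak continuity of the determinant, $\fint_{Q_2}\det\nabla w_k\dd x\to\det A$. If $\det A\le0$, then $\det\nabla w_k\to0$ in $L^1$, which contradicts \eqref{eq:barrier} and the energy bound. So $A\in\GL$.

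Apply Theorem \ref{thm:glue} to $w_k$ with $s=2$, and test quasiconvexity with $v^-$. By \eqref{eq:e1} and $W\ge1$,
\[
W(A)|Q_2|\le\int_{Q_t}W(\nabla w_k)\dd x+C\int_{Q_2\setminus Q_t}W(\nabla w_k)\dd x+o(1).
\]
Letting $k\to\infty$ gives $W(A)|Q_2|\le m(x_0)(|Q_2|+C|Q_2\setminus Q_t|)$, and we let $t\to2$.

Thus $u$ has finite energy. A diagonal argument shows that the condition in setting (A) passes to locally uniform limits, so $u\in\cA(\Omega)$. Existence follows by the direct method.
\end{proof}

\subsection{Ogden materials}

\begin{proof}[Proof of Corollary \ref{cor:ogden}]
Conditions (H0) and (H1) are clear. Multiplication by a matrix near $I$ changes singular values and determinants by factors near $1$. So (H2) follows from the convexity and doubling of $h$.

Each term of \eqref{eq:ogden} is $C^2$ on $\GL$ and is a convex function of $F$, $\cof F$ or $\det F$. As $p>3$, each is $W^{1,p}$-quasiconvex by Jensen's inequality. At a matrix in $\GL$, the Hessian of $f(F)=\sum_ks_k(F)^p$ has eigenvalues
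\[
p(p-1)s_k^{p-2},\qquad p\,\frac{s_k^{p-1}\pm s_l^{p-1}}{s_k\pm s_l}\quad(k<l),
\]
understood as limits when $s_k=s_l$. These are positive. By convexity,
\[
f(F)-f(A)-f'(A):(F-A)\ge\lambda\min\{1,|F-A|^2\}
\]
uniformly for $A\in\cK$, which gives \eqref{eq:sqc}.

In case (i), Young's inequality gives
\[
\frac{|\cof F|^2}{\det F}\le C\left(1+|\cof F|^q+(\det F)^{-s}\right)\le CW(F),
\]
so we are in setting (B). In case (ii) there is $\sigma<\frac12$ such that $h(\theta d)\le C\theta^{-\sigma}h(d)$ for all $0<\theta\le1$ and $d>0$; when $\theta d\ge1$ this follows from convexity. If $|P|\le1$, replacing $F$ by $FP$ does not increase the first two sums in \eqref{eq:ogden}. So we are in setting (C).
\end{proof}

\end{document}
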